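\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\T}{\mathbb T}
\newcommand{\CFK}{\mathrm{CFK}}
\newcommand{\HFKm}{\mathrm{HFK}^-}
\newcommand{\HFKa}{\widehat{\mathrm{HFK}}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\lab}[1]{\langle #1\rangle}
\newcommand{\ein}{\mathrm{in}}
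\newcommand{\eout}{\mathrm{out}}

\title{Knot Floer homology and Deligne--Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the knot Floer homology of any knot is the $\ell$-adic cohomology of an explicit pair of varieties over a finite field, with the Alexander grading given by Frobenius. For a positive braid, it is the compactly supported cohomology of a fiber of the Deligne--Lusztig variety over Drinfeld's half-space. A torus action and an invertible function recover the full knot Floer complex in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Knot Floer homology \cite{Knots,Ras} associates to a knot $K\subset S^3$ a bigraded complex $\CFK(K)$ of free modules over a polynomial ring in two variables, well defined up to chain homotopy equivalence. We take this ring to be $\Q[U,V]$. The Maslov and Alexander gradings $(M,A)$ of $U$ and $V$ are $(-2,-1)$ and $(0,1)$. The homology of $\CFK(K)/V$ is $\HFKm(K)$. The homology of $\CFK(K)/(U,V)$ is
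\[
\HFKa(K)=\bigoplus_{M,s}\HFKa_M(K,s),
\]
which categorifies the Alexander polynomial $\Delta_K$.

In search of a conceptual description of these last two groups, Ozsv\'ath and Szab\'o \cite{Cube} computed them from a braid by a cube of commutative algebras. Their algebras resemble those of Khovanov and Rozansky \cite{KR}, but have two extra features, both produced by counts of holomorphic disks: a twisting parameter $t$, and a family of non-local relations.

We show here that these algebras are the equivariant cohomology rings of projective varieties over $\F_q$, with $t=q$ coming from the Frobenius map. We then identify the whole of $\CFK(K)$, including the part which the cube of \cite{Cube} does not see, with the weight complex of a local system on a single variety.

Present $K$ as the closure of a braid word
\[
\beta=\sigma_{i_1}^{\pm1}\cdots\sigma_{i_N}^{\pm1}
\]
on $n\ge2$ strands. The number $r=N-n+1$ is even. Fix any prime power $q$ and any prime $\ell\nmid q$. Let $E$ be a vector space over $\overline\F_q$ with basis $\xi_1,\dots,\xi_n$, and put
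\[
\varphi\Big(\sum a_i\xi_i\Big)=\sum a_i^q\,\xi_{i+1},\qquad \xi_{n+1}=\xi_1 .
\]
Let $Y$ be the projective variety of sequences $(F_0,\dots,F_N)$ of complete flags in $E$ such that
\begin{equation}\label{eq:Y}
F_{p-1}^{\,i}=F_p^{\,i}\ \text{ for } i\ne i_p,\qquad F_N=\varphi(F_0),\qquad F_0^1=\lab{\xi_n}.
\end{equation}
Superscripts denote dimension. The variety $Y$ is defined over $\F_q$, and we will see that it has dimension $r$. The torus $\T=\Gm$ acts on it, with weight $q^{i-1}$ on $\xi_i$.

Each crossing $p\in\{1,\dots,N\}$ gives a divisor $D_p=\{F_{p-1}=F_p\}$, possibly empty. Let $D_+$ and $D_-$ be the unions of the $D_p$ over the positive and the negative crossings, and let $Y^\circ=Y-D_+-D_-$. We write $H^*(Y-D_-,D_+)$ for the \'etale cohomology over $\overline\F_q$ of $Y-D_-$ relative to $D_+-D_-$, with coefficients in $\Ql$. A subscript $j$ denotes the subspace on which the geometric Frobenius acts by $q^j$.

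\begin{theorem}\label{thm:main}
Frobenius acts semisimply on the ordinary and the $\T$-equivariant cohomology of $(Y-D_-,D_+)$, and its eigenvalues are powers of $q$. There are isomorphisms
\begin{align*}
\HFKa_M(K,s)\otimes\Ql&\cong H^{r-M}(Y-D_-,D_+)_{r/2-s},\\
\HFKm_M(K,s)\otimes\Ql&\cong H^{r-M}_\T(Y-D_-,D_+)_{r/2-s}.
\end{align*}
Under the second, $U$ acts as the generator of $H^2(B\T)$.
\end{theorem}

Suppose that $\beta$ is positive. If we drop the last condition in \eqref{eq:Y} and require $F_{p-1}\neq F_p$ for all $p$, we get the Deligne--Lusztig variety $X(\beta)$ of $GL_n(\F_q)$ \cite{DL,BM}. The line $F_0^1$ defines a map $X(\beta)\to\mathbb P^{n-1}$. Every fiber over Drinfeld's half-space, the complement of the $\varphi$-stable hyperplanes, is isomorphic to $Y^\circ$. So in this case \emph{$\HFKa(K)$ is the compactly supported cohomology of the general fiber of $X(\beta)\to\mathbb P^{n-1}$.}

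The second variable $V$ is a monodromy. The successive quotients of the flags give a line bundle for each edge of the braid diagram. Over $Y^\circ$ these lines can be transported through the crossings, and transport once around the knot gives a $\T$-invariant function
\[
f\colon Y^\circ\longrightarrow\Gm
\]
(see Section~\ref{sec:varieties}). Let $\cL_k$ be the standard unipotent local system of rank $k$ on $\Gm$. Its fiber is $\Ql[V]/V^k$, where $V$ is the logarithm of the monodromy, and its graded pieces are $\Ql,\Ql(1),\dots,\Ql(k-1)$. We write $H^*_\T(Y-D_-,D_+;f^*\cL_k)$ for the equivariant cohomology of $Y-D_-$ with coefficients in the extension by zero of $f^*\cL_k$.

\begin{theorem}\label{thm:full}
For every $k\geq1$ there is an isomorphism of $\Ql[U,V]$-modules
\[
H_*\big(\CFK(K)/V^k\big)\otimes\Ql\;\cong\;H^*_\T(Y-D_-,D_+;f^*\cL_k),
\]
with the gradings matched as in Theorem~\ref{thm:main}. More precisely, there is a complex $C(\beta)$, chain homotopy equivalent to $\CFK(K)$, such that for every $k$ the first page of the weight spectral sequence of the right-hand side is $(C(\beta)/V^k)\otimes\Ql$.
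\end{theorem}

In particular, after the indicated shifts these cohomology groups depend only on the knot, and not on $\beta$ or $q$. The known properties of knot Floer homology become statements about Frobenius.

\begin{cor}\label{cor:top}
Let $g$ be the Seifert genus of $K$.
\begin{enumerate}
\item The largest eigenvalue of Frobenius on $H^*(Y-D_-,D_+)$ is $q^{r/2+g}$. It has multiplicity one if and only if $K$ is fibered.
\item The smallest eigenvalue on $H^*_\T(Y-D_-,D_+)$ modulo $U$-torsion is $q^{r/2+\tau(K)}$.
\item For every integer $P\ge\max(1,2g-1)$ and every $|s|\le P/2$,
\[
HF^-(S^3_P(K),s)\otimes\Ql\cong\bigoplus_i\varprojlim_k H^i_\T(Y-D_-,D_+;f^*\cL_k)_{r/2-s}.
\]
\end{enumerate}
\end{cor}

The proof has two halves. On the Floer side, we extend the cube of \cite{Cube} to a model $C(\beta)$ for the full complex (Theorem~\ref{thm:cube}). Its vertices are indexed by the sets $J$ of smoothed crossings and carry algebras $\cA_J$. These are the algebras of \cite{Cube} at $t=q$, with the twisting placed on the arcs which close the braid. On the geometric side, let $Y_J=\bigcap_{p\in J}D_p$, with $Y_\emptyset=Y$.

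\begin{theorem}\label{thm:rings}
There are isomorphisms of graded rings $\cA_J\otimes\Ql\cong H^*_\T(Y_J)$, taking the edge variables to the Chern classes of the edge line bundles.
\end{theorem}

The weight spectral sequence is therefore a second cube with the same vertices. A rigidity property of the algebras $\cA_J$ forces the two differentials to agree.

Geometric constructions are known for the triply graded homology of Khovanov and Rozansky, or for parts of it. We mention Webster and Williamson \cite{WW}, Shende, Treumann and Zaslow \cite{STZ}, Galashin and Lam \cite{GL}, and Trinh \cite{Trinh}. The idea of reading a cube of resolutions as a weight spectral sequence comes from \cite{WW}. Oblomkov and Rozansky \cite{OR} define $\mathfrak{gl}(m|k)$ link homologies using Hilbert schemes. We know of no earlier construction of this kind which has been proved to give knot Floer homology.

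The cube of \cite{Cube} was studied further by Gilmore \cite{Gilmore}, by Manolescu \cite{Man}, and by Beliakova, Putyra, Robert and Wagner \cite{BPRW}, who interpret $t$ through quantum Hochschild homology. Dowlin \cite{Dowlin} used an untwisted cube, with disks crossing both kinds of basepoints, to compare knot Floer homology with Khovanov homology. The $V$-term of our differential has the shape introduced by Batson and Seed \cite{BS} and by Gorsky and Hogancamp \cite{GH}. Our results concern knots and coefficients of characteristic zero, and say nothing about integral torsion.

Section~\ref{sec:hfk} collects what we quote from Floer theory. Section~\ref{sec:alg} studies the algebras $\cA_J$ and defines $C(\beta)$, and Section~\ref{sec:cube} shows that $C(\beta)$ is the knot Floer complex. Theorem~\ref{thm:rings} is proved in Section~\ref{sec:varieties}, and Theorems~\ref{thm:main} and~\ref{thm:full} in Section~\ref{sec:proof}. We end with examples.

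\section{Knot Floer homology}\label{sec:hfk}

\subsection{Weighted grid complexes}
We use grid diagrams, with the conventions of \cite{Book}. A state of a toroidal grid is a set of lattice points, with one on each horizontal and each vertical circle. A rectangle from $\x$ to $\y$ has points of $\x$ at its SW and NE corners and points of $\y$ at the other two, and the two states agree elsewhere. It is empty if its interior misses $\x$.

Fix a sign assignment $\mathcal S$ \cite{MOST}. Give each square $s$ a weight $w(s)$ in a commutative ring, and define
\[
D\x=\sum_{\y}\ \sum_{\substack{\text{empty rectangles}\\ \rho\text{ from }\x\text{ to }\y}}\mathcal S(\rho)\prod_{s\subset\rho}w(s)\cdot\y .
\]
By the axioms for $\mathcal S$, the terms of $D^2$ cancel in pairs with the same domain, except for the thin annuli. Hence $D^2$ is multiplication by a scalar:
\begin{equation}\label{eq:curv}
D^2=\sum_{\text{rows}}\ \prod_{s\subset\text{row}}w(s)-\sum_{\text{columns}}\ \prod_{s\subset\text{column}}w(s).
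\end{equation}
Squares whose weight is not specified have weight $1$.

\begin{lemma}\label{lem:gauge}
Multiply the weights by non-zero scalars whose product along each row and each column is $1$. Then $D$ changes only by a rescaling of the states.
\end{lemma}

\begin{proof}
Two domains from a fixed state to $\x$ differ by an integer combination of rows and columns. So the product of the scalars over such a domain depends only on $\x$. Rescale $\x$ by it.
\end{proof}

In a grid diagram for $K$, vertical segments run from $X$ to $O$ and pass over horizontal ones. We regard the $X$'s as vertices and the $O$'s as edges. Thus the row of a vertex contains its incoming edge, and its column contains its outgoing edge. Give the edge $e$ the weight $U_e$, and give every $X$ the same weight $V$. The resulting complex, viewed over $\Q[U,V]$ with $U$ any one of the $U_e$, is $\CFK(K)$ \cite{MOS,MOST,Book}. For the comparison of signs with the holomorphic theory, see \cite{Sarkar,AE}.

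We also use the gradings $\gr_U=M$ and $\gr_V=M-2A$. In these, $U$, $V$ and $D$ have degrees $(-2,0)$, $(0,-2)$ and $(-1,-1)$. The absolute gradings are determined by two properties: the homology of $\CFK(K)/(U-1,V)$ is $\Q$, in $\gr_V=0$; and the graded Euler characteristic of $\HFKa(K)$ is symmetric. Because of the bigrading, rescaling $U$ or $V$ by a non-zero number does not change the isomorphism type of the complex.

\subsection{Singular links and split links}
In a grid diagram for a singular link, a double point is a square marked $XX$, whose row and column each contain two $O$'s \cite[Section~6]{Cube}. For an oriented graph $\Gamma$, let $\mathcal N(\Gamma)$ be the ideal generated by the binomials
\[
\prod_{e\text{ leaving }W}U_e-\prod_{e\text{ entering }W}U_e,
\]
where $W$ runs over all sets of vertices.

\begin{theorem}[Ozsv\'ath--Szab\'o]\label{thm:OS}
Let $\Gamma$ be a connected graph obtained from a closed braid diagram by singularizing or smoothing each crossing, possibly with further bivalent vertices. In a grid diagram for $\Gamma$, give the edges the weights $U_e$ and the vertices the weight $0$. Then the homology over $\F_2$ is isomorphic to $\F_2[U_e]/\mathcal N(\Gamma)$, as a graded module up to shift.
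\end{theorem}

This is the calculation of \cite[Section~3]{Cube}, at $t=1$ and before the linear relations are imposed. The untwisted form is discussed in \cite[Section~2]{Man}, and independence of the Heegaard diagram in \cite{Sing}.

We also need the standard vanishing of twisted Floer homology in the presence of a sphere.

\begin{lemma}\label{lem:split}
In a grid diagram for a split link $L_1\sqcup L_2$, give the edges the weights $U_e$ and the vertices the weight $0$. Then multiply the weights by non-zero rational scalars. Let $\lambda$ be the product of the scalars in the columns of $L_2$, divided by their product in the rows of $L_2$. If $\lambda\ne\pm1$, the complex is acyclic over $\Q$.
\end{lemma}

\begin{proof}
By the graded Nakayama lemma, we may set all $U_e=0$. The complex is then the fully blocked link Floer complex for a coherent system of orientations \cite{Sarkar}, twisted by a character of the group of periodic domains. The columns of $L_2$ minus its rows represent the splitting sphere, so the character takes the value $\lambda$ on that sphere.

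Twisted homology is invariant under Heegaard moves \cite[Section~8]{Props}. So we may use diagrams for $L_1$ and $L_2$ joined by a tube between two blocked regions, with one $\alpha$-circle and one $\beta$-circle around the tube, meeting twice. The two bigons on the tube exhibit this complex as the mapping cone of a unit times $1\pm\lambda$, which is invertible.
\end{proof}

\section{The algebras of singularized braids}\label{sec:alg}

\subsection{Euler circuits}
Draw $\beta$ upward, and let $\Gamma$ be the graph underlying its closure. Put a bivalent vertex $z_i$ on the arc which closes the $i$-th position. We allow any number of further bivalent vertices, which we call \emph{plain}; they will make no difference. At a crossing $p$, let $a,b$ be the outgoing edges and $c,d$ the incoming ones, each pair listed from left to right. In the ring $R=\Q[U_e]$ put
\[
L_p=U_c+U_d-U_a-U_b,\qquad u_p=U_c-U_b .
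\]
We write $U$ for the variable of the edge entering $z_1$.

For a set $J$ of crossings, let $\Gamma_J$ be obtained from $\Gamma$ by smoothing each $p\in J$ into two plain vertices. The \emph{vertex relations} of $\Gamma_J$ are
\[
\begin{aligned}
U_\ein&=U_\eout&&\text{at a plain vertex},&\qquad U_\ein&=qU_\eout&&\text{at }z_2,\dots,z_n,\\
U_cU_d&=U_aU_b&&\text{at a double point},&q^{n-1}U_\ein&=U_\eout&&\text{at }z_1 .
\end{aligned}
\]
Saturate the ideal they generate with respect to $\prod_eU_e$, and let $\cB_J$ be the quotient of $R$ by the result. Define
\[
\cA_J=\cB_J/(L_p: p\notin J).
\]
If a set $W$ of vertices omits $z_1$ and contains $k$ of the other $z_i$, then in $\cB_J$ we have
\begin{equation}\label{eq:nonlocal}
q^k\prod_{e\text{ leaving }W}U_e=\prod_{e\text{ entering }W}U_e .
\end{equation}
These are the non-local relations of \cite{Cube}. They show that $\cB_J=0$ when $\Gamma_J$ is disconnected.

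An \emph{Euler circuit} $Z$ of $\Gamma_J$ is a choice, at each double point, either to go straight ($c\to b$, $d\to a$) or to turn ($c\to a$, $d\to b$), which results in a single closed curve. Let $\nu_Z(e)$ be the number of the vertices $z_2,\dots,z_n$ which $Z$ passes on its way from $z_1$ to $e$. Each upward pass through the braid has its own value of $\nu_Z$. Hence
\begin{equation}\label{eq:distinct}
\nu_Z(c)\ne\nu_Z(d)\qquad\text{at every crossing.}
\end{equation}
The formula $U_e\mapsto q^{n-1-\nu_Z(e)}U$ defines a homomorphism $\mathrm{ev}_Z\colon\cA_J\to\Q[U]$. By \eqref{eq:distinct}, it determines $Z$.

\begin{prop}\label{prop:alg}
Suppose that $\Gamma_J$ is connected.
\begin{enumerate}
\item $\F_2[U_e]/\mathcal N(\Gamma_J)$ is a domain in which the $U_e$ are non-zero, and it has the same Hilbert series as $\cB_J$.
\item The $L_p$ with $p\notin J$ form a regular sequence on $\cB_J$.
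\item $\cA_J$ is a free $\Q[U]$-module. The map $(\mathrm{ev}_Z)_Z\colon\cA_J\to\bigoplus_Z\Q[U]$ is injective, and becomes an isomorphism on inverting $U$.
\item The Hilbert series of $\cA_J/U$ is a palindromic polynomial of degree $r-|J|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Q\subset H^1(\Gamma_J;\Z)$ be the semigroup generated by the cochains dual to the edges. Two monomials have the same class in $Q$ exactly when their exponents differ by the coboundary of an integer function $h$ on the vertices. One then passes from one monomial to the other using the binomials of the sets $\{h\ge k\}$. So the quotient by $\mathcal N(\Gamma_J)$ is the semigroup ring of $Q$, over any field.

The product of all the constants in the vertex relations is the same on the two sides. As the graph is connected, these constants can be removed by rescaling the $U_e$. Hence $\cB_J\cong\Q[Q]$, which proves (1).

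An integral class which is non-negative on every directed cycle has a non-negative integral representative: correct any representative by the coboundary of its shortest-path distance from a fixed vertex. Thus $Q$ consists of all lattice points in the cone of such classes. By Hochster's theorem \cite{Hochster}, $\cB_J$ is Cohen--Macaulay. Its dimension is $b_1(\Gamma_J)=\sigma+1$, where $\sigma=N-|J|$.

Every embedded directed cycle winds exactly once around the braid axis. So the interior lattice points of the cone form the set $w+Q$, where $w$ is the winding number class, which has degree $n$. By Stanley's reciprocity theorem \cite[Chapter~I]{Stanley}, the Hilbert series of $\cB_J$ is $h(x)/(1-x)^{\sigma+1}$, with
\begin{equation}\label{eq:pal}
h(x)=x^{\sigma+1-n}h(1/x).
\end{equation}

We next find the complex points of $\operatorname{Spec}\cA_J$. At each double point, $\{U_a,U_b\}=\{U_c,U_d\}$ as multisets. So we can resolve $\Gamma_J$ into closed curves, along which the value changes only at the $z_i$. On a curve which misses $z_1$ the value is zero, since $q^k\neq1$ for $k>0$. If the point is not the origin, the value is therefore non-zero on the curve through $z_1$.

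Suppose that there are other curves as well. Let $W$ be the vertex set of a connected component of their union. All edges entering or leaving $W$ lie on the curve through $z_1$, and that curve meets $W$ only at double points. So the two products in \eqref{eq:nonlocal} are equal and non-zero, while $k>0$. This is impossible. Hence the points of $\operatorname{Spec}\cA_J$ form the union of the lines given by the $\mathrm{ev}_Z$. There is at least one such line, by Euler's theorem.

It follows that the $L_p$ together with $U$ are a system of parameters for $\cB_J$, and so a regular sequence. This proves (2) and the freeness in (3). With \eqref{eq:pal}, it also proves (4).

Finally, near a non-zero point of the line of $Z$ we have $U_c\ne U_d$. So the relation $(U_a-U_c)(U_a-U_d)=0$ reduces there to one of its two factors, and the resulting linear relations cut out the line itself. Thus $\cA_J[U^{-1}]=\bigoplus_Z\Q[U^{\pm1}]$, which completes (3).
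\end{proof}

\subsection{The complex}
For $p\notin J$, the Euler circuits of $\Gamma_{J\cup p}$ are those of $\Gamma_J$ which turn at $p$. By \eqref{eq:distinct}, these are exactly the $Z$ with $\mathrm{ev}_Z(u_p)\ne0$. So $\cA_{J\cup p}$ is a quotient of $\cA_J$, and multiplication by $u_p$ induces a map $\cA_{J\cup p}\to\cA_J$.

Take an exterior algebra with generators $\theta_p$ and monomial basis $\theta_J$. Put
\[
C(\beta)=\bigoplus_J\cA_J[V]\,\theta_J,\qquad \rho_p=\theta_p\wedge{},\qquad \zeta_p=u_p\frac{\partial}{\partial\theta_p}.
\]
Thus $\rho_p$ and $\zeta_p$ are the unzip and zip maps of \cite{Cube}. We call a step from $J$ to $J\cup p$ \emph{forward} if $p$ is positive, and \emph{backward} if $p$ is negative. The reverse step has the opposite type.

The knot is itself an Euler circuit of $\Gamma$, the one which never turns. Write $\nu=\nu_K$, and set
\[
m_p=q^{\nu(c)}-q^{\nu(d)}\ne0 .
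\]
The differential on $C(\beta)$ is
\begin{equation}\label{eq:diff}
\partial=\sum_{p\text{ positive}}(\rho_p+m_pV\zeta_p)+\sum_{p\text{ negative}}(\zeta_p+m_pV\rho_p).
\end{equation}
Its square is $V\sum_pm_pu_p$. Modulo $L_p$ we have
\[
m_pu_p=q^{\nu(c)}(U_c-U_b)+q^{\nu(d)}(U_d-U_a),
\]
and the sum of these expressions telescopes along the knot to zero. So $\partial^2=0$.

Let $J_\pm$ be the sets of positive and negative crossings in $J$. If $x\in\cA_J$ has polynomial degree $h$, we give $xV^k\theta_J$ the gradings
\begin{equation}\label{eq:gradings}
i=2h+|J|,\qquad j=h+|J_-|-k,\qquad M=r-i,\qquad A=r/2-j.
\end{equation}

\begin{lemma}\label{lem:norm}
The homology of $C(\beta)/(U-1,V)$ is $\Q$, in $\gr_V=0$. The Euler characteristic $\chi(T)=\sum(-1)^MT^A$ of $C(\beta)/(U,V)$ satisfies $\chi(1)=1$ and $\chi'(1)=0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:alg}(3), the first complex is a direct sum over the Euler circuits $Z$ of $\Gamma$. The summand of $Z$ is a cube of isomorphisms, indexed by the subsets $J$ of the set where $Z$ turns. It is acyclic unless $Z=K$. This gives the first claim, and also $\chi(1)=1$.

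By Proposition~\ref{prop:alg}(4), the average of $A$ on $(\cA_J/U)\theta_J$ is $(|J_+|-|J_-|)/2$. Sum this with the sign $(-1)^{|J|}$ over the cube of $Z$. The result is zero unless $Z$ turns exactly once. That cannot happen, since smoothing one crossing of a knot gives two components.
\end{proof}

The following rigidity statement will be used once in Floer theory and once in geometry.

\begin{lemma}\label{lem:rigid}
Extend scalars to any field of characteristic zero. Suppose given graded $R$-modules $H_J$, isomorphic to $\cA_J$ up to shift. Suppose also given, for all $p\notin J$, homogeneous module maps $\rho\colon H_J\to H_{J\cup p}$ and $\zeta\colon H_{J\cup p}\to H_J$ with $\zeta\rho=u_p$. Assume that the forward maps anticommute around each square of the cube. Then there are isomorphisms $H_J\cong\cA_J\theta_J$ which identify these maps with $\rho_p$ and $\zeta_p$.
\end{lemma}

\begin{proof}
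Choose generators, and consider an edge of the cube with $\Gamma_{J\cup p}$ connected. Then $u_p\ne0$ in $\cA_J$, so $\rho(1)$ and $\zeta(1)$ are non-zero and their degrees add up to one. If $\zeta(1)$ were a scalar, $\cA_J$ would be a quotient of $\cA_{J\cup p}$, contrary to Proposition~\ref{prop:alg}(4). So $\rho=\lambda\rho_p$ for a non-zero scalar $\lambda$. Since $\rho$ is onto, $\zeta=\lambda^{-1}\zeta_p$.

Consider a square whose four graphs are connected. The composite of the standard forward maps around it is non-zero, as one sees on an Euler circuit which turns at both crossings. Hence the scalars $\lambda$ form a multiplicative cocycle on the cubical complex of connected resolutions. That complex is a union of faces containing the vertex $J=\emptyset$, so it is contractible. We can therefore rescale the generators to make every $\lambda$ equal to $1$.
\end{proof}

\section{A cube of resolutions for the full complex}\label{sec:cube}

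\begin{theorem}\label{thm:cube}
$C(\beta)$ is chain homotopy equivalent to $\CFK(K)$, as a bigraded complex over $\Q[U,V]$.
\end{theorem}

We start from the grid diagram argument of \cite[Section~6]{Cube}, but allow rectangles to cross the $X$'s. The differential then fails to respect the cube filtration. The point is that each backward step costs a factor of $V$.

\subsection{The grid}
Near each crossing, draw both strands entering horizontally from the same side, turning at an $X$, and leaving upward. Use two adjacent rows and two adjacent columns, and write $p$ also for the lattice point at the center of their four common squares. At a positive crossing the strands enter from the right, and the $X$'s are NW and SE of $p$. At a negative crossing they enter from the left, and the $X$'s are NE and SW of $p$. In both cases, moving the $X$'s to the other diagonal smooths the crossing.

Complete this to a grid diagram for the given projection, by making the remaining arcs rectilinear and generic. We take $z_1,\dots,z_n$ among the remaining $X$'s, and the others are the plain vertices of $\Gamma$. Assign weights as follows.
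\begin{itemize}
\item The edge $e$ has weight $U_e$, and an $X$ away from the crossings has weight $V_X$.
\item At $p$, the $X$ on the strand $d\to a$ has weight $v_p$. The $X$ on the strand $c\to b$ has weight $v_p+y_p$.
\item The weights of the $n-1$ squares in the row of $z_1$ and the columns of $z_2,\dots,z_n$ are multiplied by $q$.
\end{itemize}
The $V_X$, $v_p$ and $y_p$ are independent variables with the degree of $V$. We call them the \emph{$V$-variables}. Let $\cM$ be the free module on the states, over the polynomial ring in all the variables.

For a set $I$ of crossings, move the $X$'s at each $p\in I$ to the other diagonal and give both the weight $v_p$. Let $D_I$ be the resulting operator on $\cM$, and let $\omega=D_\emptyset^2$. By \eqref{eq:curv}, the crossing $p$ contributes $v_pL_p+y_pu_p$ to $\omega$, and
\begin{equation}\label{eq:DI}
D_I^2=\omega-\sum_{p\in I}y_pu_p.
\end{equation}

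The \emph{specialization} of the $V$-variables gives $z_1$ the weight $V$, and gives every other $X$ the weight $q^{\nu(e)}V$, where $e$ is its incoming edge. It sends $y_p$ to $m_pV$. If we also replace $U_e$ by $q^{-\nu(e)}U_e$, the scalar factors have product $1$ along every row and column. By Lemma~\ref{lem:gauge}, $\omega$ specializes to zero and $(\cM,D_\emptyset)$ specializes to $\CFK(K)$.

Let $\mu_p$ multiply the states containing $p$ by $v_p$ and fix the other states. For a rectangle from $\x$ to $\y$, the multiplicities in the four squares at $p$ satisfy
\begin{equation}\label{eq:corner}
n_{NE}+n_{SW}-n_{NW}-n_{SE}=[p\in\x]-[p\in\y].
\end{equation}
Hence, for $p\notin I$ and modulo $y_p$,
\begin{equation}\label{eq:mu}
D_I\mu_p\equiv\mu_pD_{I\cup p}\quad(p\text{ positive}),\qquad
D_{I\cup p}\mu_p\equiv\mu_pD_I\quad(p\text{ negative}).
\end{equation}
We grade $(\cM,D_I)$ as follows. Start from the gradings for the knot, and subtract $2$ from $\gr_V(\x)$ for each $p\in I_+\cap\x$ and add $2$ for each $p\in I_-\cap\x$. By \eqref{eq:corner}, $D_I$ has degree $(-1,-1)$, and the maps $\mu_p$ in \eqref{eq:mu} have degree zero.

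\subsection{Resolving the crossings}
For each $p$, let $W_p$ be the vector space with basis $\lab\times,\lab0,\lab1$. Call a label \emph{smooth} if it is $\lab1$ at a positive crossing or $\lab0$ at a negative one. The label $\lab\times$ and the smooth label have degree zero, and $\deg\lab0-\deg\lab1=(1,1)$. Define $\tau_p$ on $W_p$ by
\[
\lab\times\mapsto0,\qquad\lab0\mapsto\lab1,\qquad\lab1\mapsto y_pu_p\lab0 .
\]
Let $\widetilde\cM=\cM\otimes\bigotimes_pW_p$. On each summand let $D$ act as $D_I$, where $I$ is the set of crossings not labeled $\lab\times$. Put $\widetilde D=D+\sum_p\tau_p$, with the Koszul sign rule.

By \eqref{eq:DI}, $\widetilde D^2=\omega$. The pair $(\widetilde\cM,\widetilde D)$ is a direct sum over the sets $I$. Each summand with $I\ne\emptyset$ is contractible, by the homotopy $\lab1\mapsto\lab0$ at any $p\in I$. So $\widetilde\cM$ is homotopy equivalent to $(\cM,D_\emptyset)$.

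We now change basis. Define
\[
\eta_p=\mu_p\otimes(\lab1\mapsto\lab\times)\quad(p\text{ positive}),\qquad
\eta_p=\mu_p\otimes(\lab\times\mapsto\lab0)\quad(p\text{ negative}),
\]
where the other labels are sent to zero. These operators have degree zero, square to zero, and commute with one another. Put
\[
D'=\prod_p(1-\eta_p)\cdot\widetilde D\cdot\prod_p(1+\eta_p).
\]
Let $\widetilde\cM_J$ be the sum of the summands in which $J$ is the set of crossings with smooth labels.

\begin{lemma}\label{lem:back}
\begin{enumerate}
\item A component $\widetilde\cM_J\to\widetilde\cM_{J'}$ of $D'$ is divisible by the product of the $y_p$, over all crossings $p$ at which it goes backward.
\item Set the $V$-variables to zero. Then $\widetilde\cM_J$, with the component of $D'$ which preserves it, is the iterated mapping cone of the maps $\mu_p$, $p\notin J$, between the complexes $(\cM,D_I)$ with $I\supseteq J$.
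\end{enumerate}
\end{lemma}

\begin{proof}
Work modulo $y_p$. By \eqref{eq:mu}, $\eta_p$ commutes with $D$. It also commutes with $\tau_{p'}$ for $p'\ne p$. So conjugation by $1+\eta_p$ adds to $\widetilde D$ the single term $\tau_p\eta_p-\eta_p\tau_p$. This term is
\[
-\mu_p\otimes(\lab0\mapsto\lab\times)\quad(p\text{ positive}),\qquad
\mu_p\otimes(\lab\times\mapsto\lab1)\quad(p\text{ negative}).
\]
In both cases it joins the two labels which are not smooth. The only other term which changes the label of $p$ is $\lab0\mapsto\lab1$, and that goes forward. The remaining conjugations do not affect the label of $p$. So a component going backward at $p$ is divisible by $y_p$. As the $y_p$ are independent variables, (1) follows. The same computation at all crossings gives (2).
\end{proof}

\subsection{The vertices}
Let $H_J$ be the homology of the complex in Lemma~\ref{lem:back}(2). In this subsection all the $V$-variables are zero.

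\begin{prop}\label{prop:vertex}
As a graded $R$-module, $H_J$ is isomorphic to $\cA_J$, up to shift. In particular it lies in a single $\gr_V$.
\end{prop}

\begin{proof}
If $\Gamma_J$ is disconnected, then $J$ contains every crossing between the positions $i$ and $i+1$, for some $i$. Each $(\cM,D_I)$ with $I\supseteq J$ is then acyclic, by Lemma~\ref{lem:split} with $\lambda=q^{n-i}$. So $H_J=0$.

Assume from now on that $\Gamma_J$ is connected. When one diagonal at $p$ has weight zero, the states containing $p$ form a subcomplex or a quotient complex. An empty rectangle between two such states misses the four squares at $p$. Let $G$ be the subquotient generated by the states which contain every $p\notin J$. It is the same for all $I\supseteq J$. On deleting the two circles through each such $p$, we see that $G$ is the grid complex of $\Gamma_J$, with signs and factors $q$. We proceed in three steps.

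\emph{Step 1: the vertex relations hold in $H_*(G)$.} At a bivalent vertex, give its square an indeterminate weight. The linear term of \eqref{eq:curv} is then a homotopy for the relation.

At $p\notin J$, enlarge $G$ by allowing states which omit this one point. Give the NE and SW squares indeterminate weights $\alpha_1,\alpha_2$, and the NW and SE squares weights $\gamma_1,\gamma_2$. By \eqref{eq:corner}, the differential has the form
\[
\partial_0+\sum_i\alpha_i\phi_i+\sum_j\gamma_j\psi_j+\sum_{i,j}\alpha_i\gamma_jh_{ij}+\alpha_1\alpha_2\gamma_1\gamma_2h .
\]
Here $\phi_i$ maps $G$ to the span of the states omitting $p$, the $\psi_j$ map back, and $h_{ij}$ and $h$ involve only states omitting $p$. By \eqref{eq:curv} the square of the differential is $\sum\alpha_i\gamma_j\kappa_{ij}$, where
\[
\{\kappa_{11},\kappa_{22}\}=\{U_c,U_d\},\qquad\{\kappa_{12},\kappa_{21}\}=\{-U_a,-U_b\}.
\]
Compare coefficients. The $\phi_i$ and $\psi_j$ anticommute with $\partial_0$. On $G$ we have $\psi_j\phi_i=\kappa_{ij}$, and on the other states $\phi_i\psi_j$ is homotopic to $\kappa_{ij}$. So on $G$,
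\[
\kappa_{11}\kappa_{22}=\psi_1(\phi_1\psi_2)\phi_2\simeq\kappa_{12}\,\psi_1\phi_2=\kappa_{12}\kappa_{21}.
\]
This is the relation $U_cU_d=U_aU_b$. We also record that, on $G$,
\begin{equation}\label{eq:L}
(\psi_1+\psi_2)(\phi_1+\phi_2)=L_p .
\end{equation}

\emph{Step 2: $H_*(G)\cong\cB_J$.} First omit the factors $q$, and work over the localization $\Z_{(2)}$. By Theorem~\ref{thm:OS} and Proposition~\ref{prop:alg}(1), the homology modulo $2$ has three properties: it is cyclic, each $U_e$ acts injectively on it, and it has the Hilbert series of $\cB_J$, up to shift. Being cyclic, it lies in a single $\gr_V$. By universal coefficients, the homology over $\Z_{(2)}$ lies in the same $\gr_V$, is torsion-free, and reduces to the homology modulo $2$. By Nakayama's lemma, the three properties hold over $\Z_{(2)}$, and hence over $\Q$.

Now restore the factors $q$. Since $\Gamma_J$ is connected, we can rescale the $U_e$ so that the scalars have the same product along the row and the column of each vertex. The squares of the vertices are never crossed, so we may assign them the inverse scalars. By Lemma~\ref{lem:gauge}, the factors $q$ amount to a rescaling of the variables, and the three properties persist.

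By Step 1 and the first two properties, $H_*(G)$ is a quotient of $\cB_J$. By the third, it equals $\cB_J$.

\emph{Step 3: the iterated cone.} Now $\mu_p$ is the projection onto the states which omit $p$. If $\x$ omits some $p\notin J$, the cube of copies of $\x$ is contractible for the differential $\sum\pm\mu_p$. We contract it by inverting $\mu_p$ for the first such $p$. The perturbation lemma then gives an $R$-linear homotopy equivalence of the iterated cone with a cube of copies of $G$. The new differential is a sum of zigzags. A zigzag with $k+1$ rectangles moves $k$ steps in the cube, against the direction of the $\mu_p$.

The terms with $k=0$ give the differential of $G$. In a term with $k=1$ in the direction $p$, the middle state contains every other $p'\notin J$. This is because the weights at $p'$ are the same for both rectangles, and they allow $p'$ either only to be gained or only to be lost. By \eqref{eq:L}, the sum of these terms is $\pm L_p$.

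Filter by the position in the cube. By Step 2, the first page is the Koszul complex of the $L_p$ on $\cB_J$. By Proposition~\ref{prop:alg}(2), its homology is $\cA_J$, in a single filtration level. Hence $H_J\cong\cA_J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Consider the two components of $D'$ along an edge of the cube in the direction $p$. Take the constant term of the forward one and the coefficient of $y_p$ in the backward one, with all the $V$-variables set to zero. By $D'^2=\omega$ and Lemma~\ref{lem:back}(1), these induce $R$-linear maps between the $H_J$, and the forward maps anticommute.

Next take the coefficient of $y_p$ in the component of $D'^2=\omega$ which preserves $\widetilde\cM_J$, for $p\notin J$. It shows that the composite $H_J\to H_{J\cup p}\to H_J$ is $u_p$. By Proposition~\ref{prop:vertex} and Lemma~\ref{lem:rigid}, we can identify $H_J$ with $\cA_J\theta_J$ so that these maps are $\rho_p$ and $\zeta_p$.

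The non-zero $H_J$ are all connected to one another by non-zero maps. So their gradings are given by \eqref{eq:gradings}, up to one overall shift. In particular, on $H_J$ the grading $\gr_V$ is a constant minus the \emph{height} $|J_+|-|J_-|$.

Now specialize the $V$-variables, so that $(\widetilde\cM,D')$ becomes homotopy equivalent to $\CFK(K)$. The vertex complexes and their homologies are free over $\Q[U]$. So each vertex complex retracts onto $H_J$ by a homogeneous, $\Q[U]$-linear deformation retraction. Treat the rest of $D'$ as a perturbation. Its terms without $V$ strictly raise the height. By Lemma~\ref{lem:back}(1), its terms with $V^k$ lower the height by at most $k$. The perturbation series is finite, since both the height and the $\gr_V$ of the generators are bounded. We obtain a homotopy equivalent complex on $\bigoplus_JH_J[V]$.

In this complex, a term with $V^k$ still lowers the height by at most $k$. But it has $\gr_V$-degree $-1$, so it lowers the height by exactly $2k-1$. Hence $k\le1$. If $k=0$, the term is a single forward step. If $k=1$, it is a single backward step, with the coefficient $y_p=m_pV$. So the differential is \eqref{eq:diff}. Finally, the overall shift in the gradings is zero, by Lemma~\ref{lem:norm}.
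\end{proof}

\section{The varieties}\label{sec:varieties}

\subsection{Local structure}
Let $\Lambda=\lab{\xi_n}$ and $\Lambda'=\lab{\xi_1}$. The map $\varphi$ induces a semilinear bijection
\[
\bar\varphi\colon E/\Lambda\longrightarrow E/\Lambda',\qquad\xi_i\mapsto\xi_{i+1}\quad(i<n).
\]
The last two conditions in \eqref{eq:Y} say exactly that
\begin{equation}\label{eq:zip}
F_0^1=\Lambda,\qquad F_N^1=\Lambda',\qquad\bar\varphi(F_0/\Lambda)=F_N/\Lambda' .
\end{equation}
(Data of this kind occur in the theory of $F$-zips \cite{MW}.) The torus $\T$ commutes with $\bar\varphi$, although not with $\varphi$, and this is why it acts on $Y$.

This description also shows that all fibers over Drinfeld's half-space are isomorphic. If $\lab v$ lies in no $\varphi$-stable hyperplane, then $\varphi v,\dots,\varphi^nv$ is a basis. Put $\xi_1'=c_0\varphi v$ and $\xi'_{i+1}=\varphi\xi_i'+c_i\varphi v$. Extracting $q$-th roots, we can choose the $c_i$ so that $\xi_n'=v$. In the basis $\xi_i'$, the fiber over $\lab v$ is given by \eqref{eq:zip}.

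The equations \eqref{eq:Y} need not define a smooth scheme. The next lemma shows that \'etale cohomology does not notice this.

\begin{lemma}\label{lem:smooth}
There are a smooth connected group $H_1$, a smooth variety $S$ of pure dimension $r+\dim H_1$, and a universal homeomorphism $H_1\times Y\to S$, with the following property. The sets $H_1\times D_p$ map onto smooth divisors which meet transversally.
\end{lemma}

\begin{proof}
The sequences of flags satisfying only the first condition in \eqref{eq:Y} form an iterated $\mathbb P^1$-bundle over the flag variety. In it, the conditions $F_{p-1}=F_p$ define transverse smooth divisors. The map $(F_0^1,F_N^1)$ is $GL_n$-equivariant, so it is a fiber bundle over the open orbit of pairs of distinct lines. Its fiber $S_0$ over $(\Lambda,\Lambda')$ is therefore smooth, with transverse smooth divisors. It has dimension $\binom n2+N-2(n-1)$.

Let $\mathcal I\cong GL_{n-1}$ be the variety of $q$-semilinear bijections $\psi\colon E/\Lambda\to E/\Lambda'$. Let $S_1\subset S_0\times\mathcal I$ be defined by $\psi(F_0/\Lambda)=F_N/\Lambda'$. This is a bundle over $S_0$ whose fiber is a Borel subgroup of $GL_{n-1}$. So $S_1$ is smooth of dimension $r+(n-1)^2$, again with transverse divisors.

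Let $H\subset GL_n$ be the stabilizer of $\Lambda$ and $\Lambda'$. The projection $S_1\to\mathcal I$ is $H$-equivariant, and its fiber over $\bar\varphi$ is $Y$. Suppose that $h\in H(\overline\F_q)$ fixes $\bar\varphi$. Then, by induction, $h$ preserves all the subspaces $\lab{\xi_1,\dots,\xi_i}$ and $\lab{\xi_i,\dots,\xi_n}$. So $h$ is diagonal, and it follows that $h\in\T$.

Let $H_1=\{h\in H:h\xi_1=\xi_1\}$. It has dimension $(n-1)^2$, and the stabilizer of $\bar\varphi$ in $H_1$ is infinitesimal. So the orbit map of $H_1$ is a universal homeomorphism onto an open subset of $\mathcal I$. Let $S$ be the preimage of this subset in $S_1$. The base change of the orbit map to $S$ is the action map $H_1\times Y\to S$.
\end{proof}

Universal homeomorphisms preserve the \'etale site. So each $Y_J$ is empty or is a rational homology manifold of pure dimension $r-|J|$. Moreover, local statements about sheaves on $Y$ may be checked on $S$, where the divisor has normal crossings.

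\subsection{Line bundles and the function}
If the edge $e$ lies in position $i$, after $p$ crossings, let $\cE_e=F_p^{\,i}/F_p^{\,i-1}$. The edges leaving and entering $z_i$ correspond to $p=0$ and $p=N$ respectively. There are the following equivariant isomorphisms.
\begin{itemize}
\item For $i\ge2$, the map $\bar\varphi$ gives $\cE_\ein\cong\cE_\eout^{\otimes q}$ at $z_i$.
\item At $z_1$, the bundles $\cE_\ein=\Lambda'$ and $\cE_\eout=\Lambda$ are constant, of weights $1$ and $q^{n-1}$.
\item At a crossing, $\cE_c\otimes\cE_d\cong\cE_a\otimes\cE_b$. Indeed, $\cE_c$ and $\cE_a$ are lines in the same plane bundle, with quotients $\cE_d$ and $\cE_b$.
\end{itemize}
The map $\cE_c\to\cE_b$ through this plane bundle is a section $s_p$ of $\cE_c^{-1}\otimes\cE_b$, which vanishes exactly on $D_p$. On $S$, the same section cuts out the corresponding smooth divisor with multiplicity one. We have
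\[
\bigotimes_p(\cE_c^{-1}\otimes\cE_b)^{m_p}\cong\bigotimes_p(\cE_c^{-1}\otimes\cE_b)^{q^{\nu(c)}}\otimes(\cE_d^{-1}\otimes\cE_a)^{q^{\nu(d)}} .
\]
The right-hand side telescopes along the knot to $\Lambda^{-1}\otimes(\Lambda')^{q^{n-1}}$, which is equivariantly trivial. We can therefore define
\[
f=\prod_ps_p^{m_p}.
\]
This is an invertible, $\T$-invariant function on $Y^\circ$, defined over $\F_q$.

\subsection{Cohomology of the strata}
We fix an identification $\Ql(1)\cong\Ql$ of vector spaces, and keep track of the action of Frobenius.

\begin{proof}[Proof of Theorem~\ref{thm:rings}]
The weights of $\T$ on $E$ are distinct. So a fixed point of $Y_J$ consists of coordinate flags, and it labels each edge by a basis vector. At a crossing the two labels either keep their positions or are exchanged, and they keep their positions if $p\in J$. The index of the label drops by one on passing $z_2,\dots,z_n$. It is $n$ on leaving $z_1$, and $1$ on entering $z_1$.

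Such a labeling cannot have a closed curve which misses $z_1$. Hence the fixed points correspond to the Euler circuits $Z$ of $\Gamma_J$, and $\cE_e$ has weight $q^{n-1-\nu_Z(e)}$ at $Z$. If $\Gamma_J$ is disconnected, the projective variety $Y_J$ has no fixed point, so it is empty and both rings vanish.

Suppose that $\Gamma_J$ is connected. By Lemma~\ref{lem:smooth}, $H^*(Y_J)$ satisfies Poincar\'e duality in dimension $r-|J|$. Hence $H^i(Y_J)$ is pure of weight $i$ \cite{Weil}. The Leray spectral sequence over $B\T$ degenerates by weights, so $H^*_\T(Y_J)$ is a free $\Ql[U]$-module, with quotient $H^*(Y_J)$ modulo $U$. By the localization theorem, restriction to the fixed points embeds it in $\bigoplus_Z\Ql[U]$.

The classes $c_1(\cE_e)$ restrict to $\mathrm{ev}_Z(U_e)$. By Proposition~\ref{prop:alg}(3), they generate a copy of $\cA_J\otimes\Ql$. We obtain an inclusion
\[
\cA_J\otimes\Ql\subset H^*_\T(Y_J)
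\]
of free graded $\Ql[U]$-modules of the same finite rank. On both sides, the average cohomological degree of a homogeneous basis is $r-|J|$. On the left this is Proposition~\ref{prop:alg}(4), and on the right it is Poincar\'e duality. So the determinant of the inclusion is non-zero and has degree zero, and the inclusion is an equality.
\end{proof}

In particular each non-empty $Y_J$ is connected and has no odd cohomology, and Frobenius acts on $H^{2h}_\T(Y_J)$ by $q^h$.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:full}}\label{sec:proof}

Let $\jmath_+\colon Y^\circ\to Y-D_-$ and $\jmath_-\colon Y-D_-\to Y$ be the inclusions, and put
\[
\cF_k=R\jmath_{-*}\,\jmath_{+!}\,f^*\cL_k[r].
\]
Then $H^i_\T(Y-D_-,D_+;f^*\cL_k)=H^{i-r}_\T(Y,\cF_k)$. We use the weight filtration on mixed perverse sheaves \cite[Section~5.3]{BBD}. All our sheaves are $\T$-equivariant. Equivariant statements are understood, in any given range of degrees, on the projective varieties $(\mathbb A^t-0)\times^\T Y$ for large $t$.

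\begin{prop}\label{prop:E1}
The first page of the weight spectral sequence for $H^*_\T(Y,\cF_k)$ is isomorphic to $(C(\beta)/V^k)\otimes\Ql$, compatibly for all $k$. The part of bidegree $(i,j)$ contributes to $H^{i-r}_\T(Y,\cF_k)$, and Frobenius acts on it by $q^j$. For ordinary cohomology the same holds, with $U$ set to zero.
\end{prop}

\begin{proof}
Both inclusions are affine. So $\cF_k$ is perverse, and the powers of $V$ filter it with quotients $\cF_1(t)$, for $0\le t<k$. By Lemma~\ref{lem:smooth}, the weight-graded pieces of $\cF_1$ are the usual ones for a divisor with normal crossings:
\[
\cP_J=\Q_{\ell,Y_J}[r-|J|](-|J_-|),\qquad\text{of weight }r+|J_-|-|J_+| .
\]
Since passing to $\gr^W$ is exact,
\[
\gr^W\cF_k=\bigoplus_J\ \bigoplus_{0\le t<k}\cP_J(t),
\]
and $V$ identifies each copy of $\cP_J$ with the next. This splitting is canonical, because the non-zero summands of a given weight are simple and have distinct supports. By Theorem~\ref{thm:rings}, the first page has the stated underlying module, degrees and eigenvalues.

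It remains to find the differential $d_1$. It is linear over the Chern classes and over $V$. Its components are induced by the extension classes between summands of adjacent weights. The strata and their intersections are homology manifolds of the expected dimensions, so over $\overline\F_q$ we have
\[
\operatorname{Ext}^1(\cP_J,\cP_{J'})\cong H_\T^{1-|J\triangle J'|}(Y_{J\cup J'}).
\]
For summands of adjacent weights, $|J\triangle J'|$ is odd. So only a single step, at some crossing $p$, can contribute. Since $d_1$ lowers the weight by one, this is either a forward step which preserves $t$, or a backward step which raises $t$ by one. All these components are determined by $\cF_2$.

For $p\notin J$ with $Y_{J\cup p}$ non-empty, the two extension groups between $\cP_J$ and $\cP_{J\cup p}$ are one-dimensional. They are spanned by the restriction map and the Gysin map. We normalize the Gysin map by the section $s_p$, so that the composite on $H^*_\T(Y_J)$ is multiplication by $c_1(\cE_c^{-1}\otimes\cE_b)=-u_p$. The two components of $d_1$ are scalar multiples of these two maps. We claim that the product of the two scalars is $\varepsilon m_p$, for a universal sign $\varepsilon$.

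The scalars can be computed \'etale locally at a point of $Y_{J\cup p}$. By Lemma~\ref{lem:smooth}, we may assume that the $s_{p'}$ which vanish there are coordinates on a smooth variety. Locally $\cF_1$ is an exterior product. It has one factor for each of these coordinates, namely the $!$-extension or the $*$-extension of the constant sheaf from the punctured line, according to the sign of the crossing.

The class of the extension $\cF_2$ of $\cF_1$ by $\cF_1(1)$ is cup product with the Kummer class of $f$. Locally this class is $\sum m_{p'}[s_{p'}]$, since a unit has locally trivial Kummer class. Only the term $m_p[s_p]$ contributes in the direction $p$. So both components come from the factor at $p$. They carry the same Koszul sign from the other factors, and these signs cancel in the product.

We are reduced to a unipotent local system on the punctured line, whose monodromy has logarithm $m_pV$. In the gluing description of perverse sheaves on the line \cite{Beilinson}, the two extension classes are the two maps between nearby and vanishing cycles. Their composite is the logarithm of the monodromy, for the $!$-extension and the $*$-extension alike. This proves the claim.

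Divide each backward component by $-\varepsilon m_pV$. The resulting maps satisfy $\zeta\rho=u_p$. This also holds when $Y_{J\cup p}$ is empty, since then $u_p=0$ in $\cA_J$. The forward maps anticommute, because $d_1^2=0$. By Lemma~\ref{lem:rigid}, $d_1$ is the differential \eqref{eq:diff}, with $V$ replaced by $-\varepsilon V$. The sign is removed by multiplying the part of bidegree $(i,j)$ by $(-\varepsilon)^j$.

The statement for ordinary cohomology follows, since $H^*(Y_J)=H^*_\T(Y_J)/U$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:full}]
Suppose that a term of bidegree $(i,j)$ comes from a summand of weight $w$. By \eqref{eq:gradings},
\[
2j=i-r+w .
\]
The differential $d_t$ raises $i$ by one, lowers $w$ by $t$, and commutes with Frobenius. So it vanishes for $t\ge2$.

For fixed $i$, Frobenius acts on the graded pieces of $H^{i-r}_\T(Y,\cF_k)$ by distinct scalars. It is therefore semisimple, and its eigenspaces split the filtration. The operators $U$ and $V$ carry eigenspaces to eigenspaces, so the splitting respects them. By Proposition~\ref{prop:E1}, we get an isomorphism of $\Ql[U,V]$-modules
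\[
H^*_\T(Y-D_-,D_+;f^*\cL_k)\cong H_*\big(C(\beta)/V^k\big)\otimes\Ql .
\]
Together with Theorem~\ref{thm:cube} and \eqref{eq:gradings}, this proves Theorem~\ref{thm:full}. The case $k=1$, and the same argument for ordinary cohomology, give Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
The extreme Alexander gradings of $\HFKa(K)$ are $\pm g$ \cite{Genus}, and the groups there have rank one exactly when $K$ is fibered \cite{Ni}. This gives (1). The largest Alexander grading of a non-torsion element of $\HFKm(K)$ is $-\tau(K)$ \cite{Book}, which gives (2). By the large surgery formula \cite{Knots,Ras}, $HF^-(S^3_P(K),s)$ is the homology of $\CFK(K)$ in Alexander grading $s$. In each bidegree, $C(\beta)/V^k$ agrees with $C(\beta)$ for large $k$. This gives (3).
\end{proof}

\section{Examples}

\subsection{The trefoil}
Let $\beta=\sigma_1^3$, so that $r=2$. A flag is a point of $\mathbb P^1$, and $F_0=\lab{\xi_2}$ and $F_3=\lab{\xi_1}$ are fixed. So $Y=\mathbb P^1\times\mathbb P^1$. Its cohomology ring is generated by two classes of square zero, and this is the algebra computed for the singularized trefoil in \cite[Section~7]{Cube}.

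Write $F_1=\lab{\xi_1+x\xi_2}$ and $F_2=\lab{y\xi_1+\xi_2}$. Then
\[
Y^\circ=\{(x,y):xy\ne1\},\qquad f=\pm(1-xy)^{q-1}.
\]
The compactly supported cohomology of $Y^\circ$ is one-dimensional in each of the degrees $2$, $3$ and $4$, with eigenvalues $1$, $q$ and $q^2$. This gives generators with $(M,A)=(0,1)$, $(-1,0)$ and $(-2,-1)$, as expected for the right-handed trefoil. The Kummer class of $f$ spans $H^1(Y^\circ)$. By duality, cup product with it maps $H^3_c$ onto $H^4_c$. This is the arrow labeled $V$ in $\CFK(K)$.

\subsection{The figure-eight knot}
Let $\beta=(\sigma_1\sigma_2^{-1})^2$. The graph $\Gamma$ has five Euler circuits, so $Y$ is a surface with even Betti numbers $1,3,1$. Each of $D_+$ and $D_-$ consists of two disjoint curves, and each curve of $D_+$ meets each curve of $D_-$ in one point. For the eigenvalues $1$, $q$ and $q^2$, the weight complexes are
\[
\Ql\to\Ql^2,\qquad\Ql^2\to\Ql^3\oplus\Ql^4\to\Ql^2,\qquad\Ql^2\to\Ql,
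\]
beginning in degrees $0$, $1$ and $3$. The first is injective and the last is surjective. In the middle one, the summand $\Ql^4$ of the four points shows that the first map is injective and the second is surjective. So the cohomology has dimensions $1,3,1$ in degrees $1,2,3$. This is $\HFKa(K)$, supported on the diagonal $M=A$.

\subsection{Torus knots}
Theorem~\ref{thm:main} can also be read in the other direction, as a calculation in algebraic geometry. Let $\beta=(\sigma_1\cdots\sigma_{n-1})^m$, with $m>0$ prime to $n$. The knot Floer homology of a torus knot has one generator for each non-zero coefficient of $\Delta_K$ \cite{Lens}. So, for every $q$, no cancellation occurs in the Lefschetz formula
\[
\#Y^\circ(\F_q)=q^{r/2}\Delta_K(q).
\]
For example, if $\beta=(\sigma_1\sigma_2)^4$, then $Y^\circ$ has dimension six. Its compactly supported cohomology is one-dimensional in the degrees $6,7,8,11,12$, with eigenvalues $1,q,q^3,q^5,q^6$, and vanishes in all other degrees.

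\begin{thebibliography}{99}

\bibitem{AE} A.~Alishahi and E.~Eftekhary, \emph{A refinement of sutured Floer homology}, J. Symplectic Geom. 13 (2015).

\bibitem{BS} J.~Batson and C.~Seed, \emph{A link-splitting spectral sequence in Khovanov homology}, Duke Math. J. 164 (2015).

\bibitem{Beilinson} A.~Beilinson, \emph{How to glue perverse sheaves}, in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289, Springer, 1987.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BPRW} A.~Beliakova, K.~Putyra, L.-H.~Robert and E.~Wagner, \emph{A proof of Dunfield--Gukov--Rasmussen conjecture}, arXiv:2210.00878.

\bibitem{BM} M.~Brou\'e and J.~Michel, \emph{Sur certains \'el\'ements r\'eguliers des groupes de Weyl et les vari\'et\'es de Deligne--Lusztig associ\'ees}, in: Finite reductive groups, Progr. Math. 141, Birkh\"auser, 1997.

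\bibitem{Weil} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem{DL} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem{Dowlin} N.~Dowlin, \emph{A spectral sequence from Khovanov homology to knot Floer homology}, J. Amer. Math. Soc. 37 (2024).

\bibitem{GL} P.~Galashin and T.~Lam, \emph{Positroids, knots, and $q,t$-Catalan numbers}, Duke Math. J. 173 (2024).

\bibitem{Gilmore} A.~Gilmore, \emph{Invariance and the knot Floer cube of resolutions}, Quantum Topol. 7 (2016).

\bibitem{GH} E.~Gorsky and M.~Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov--Rozansky homology}, Geom. Topol. 26 (2022).

\bibitem{Hochster} M.~Hochster, \emph{Rings of invariants of tori, Cohen--Macaulay rings generated by monomials, and polytopes}, Ann. of Math. 96 (1972).

\bibitem{KR} M.~Khovanov and L.~Rozansky, \emph{Matrix factorizations and link homology II}, Geom. Topol. 12 (2008).

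\bibitem{Man} C.~Manolescu, \emph{An untwisted cube of resolutions for knot Floer homology}, Quantum Topol. 5 (2014).

\bibitem{MOS} C.~Manolescu, P.~Ozsv\'ath and S.~Sarkar, \emph{A combinatorial description of knot Floer homology}, Ann. of Math. 169 (2009).

\bibitem{MOST} C.~Manolescu, P.~Ozsv\'ath, Z.~Szab\'o and D.~Thurston, \emph{On combinatorial link Floer homology}, Geom. Topol. 11 (2007).

\bibitem{MW} B.~Moonen and T.~Wedhorn, \emph{Discrete invariants of varieties in positive characteristic}, Int. Math. Res. Not. (2004).

\bibitem{Ni} Y.~Ni, \emph{Knot Floer homology detects fibred knots}, Invent. Math. 170 (2007).

\bibitem{OR} A.~Oblomkov and L.~Rozansky, \emph{Matrix factorizations and $\mathfrak{gl}(m|k)$-quantum invariants}, preprint, 2022.

\bibitem{Sing} P.~Ozsv\'ath, A.~Stipsicz and Z.~Szab\'o, \emph{Floer homology and singular knots}, J. Topol. 2 (2009).

\bibitem{Book} P.~Ozsv\'ath, A.~Stipsicz and Z.~Szab\'o, \emph{Grid homology for knots and links}, Math. Surveys Monogr. 208, Amer. Math. Soc., 2015.

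\bibitem{Cube} P.~Ozsv\'ath and Z.~Szab\'o, \emph{A cube of resolutions for knot Floer homology}, J. Topol. 2 (2009); arXiv:0705.3852.

\bibitem{Genus} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. 8 (2004).

\bibitem{Knots} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).

\bibitem{Props} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004).

\bibitem{Lens} P.~Ozsv\'ath and Z.~Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology 44 (2005).

\bibitem{Ras} J.~Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University, 2003.

\bibitem{Sarkar} S.~Sarkar, \emph{A note on sign conventions in link Floer homology}, Quantum Topol. 2 (2011).

\bibitem{STZ} V.~Shende, D.~Treumann and E.~Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. 207 (2017).

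\bibitem{Stanley} R.~Stanley, \emph{Combinatorics and commutative algebra}, second edition, Progr. Math. 41, Birkh\"auser, 1996.

\bibitem{Trinh} M.-T.~Trinh, \emph{From the Hecke category to the unipotent locus}, arXiv:2106.07444.

\bibitem{WW} B.~Webster and G.~Williamson, \emph{A geometric construction of colored HOMFLYPT homology}, Geom. Topol. 21 (2017).

\end{thebibliography}

\end{document}
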